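\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\si}{\sigma}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\lc}{lc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prob}{Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

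\begin{document}

\title{Simple Noetherian algebras without finite presentations over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that over every field there is a finitely generated simple Noetherian domain which is not finitely presented. The example given by Resco and Small in 1993 requires an imperfect base field. Our algebras are skew Laurent extensions of quantum tori of infinite rank, and they stay Noetherian under every commutative Noetherian extension of scalars. Over each field we obtain continuum many such algebras which cannot even be embedded in a finitely presented algebra. We also prove that every countable field is the center of a finitely generated simple Noetherian ring of Krull dimension one.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $C$ be a commutative ring and let $\bq=(q_{ij})_{i,j\in S}$ be a matrix of units of $C$ with $q_{ii}=1$ and $q_{ji}=q_{ij}^{-1}$. The associated \emph{quantum torus} of rank $|S|$ is the $C$-algebra generated by elements $y_i$ and their inverses, subject to
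\begin{equation}\label{eq:torus}
y_iy_j=q_{ij}y_jy_i,\qquad i,j\in S.
\end{equation}
Quantum tori of finite rank were studied by McConnell and Pettit \cite{MP} as multiplicative analogues of the Weyl algebras. They are also among the most basic twisted generalized Weyl algebras. For the latter class Hartwig and \"Oinert \cite{HO} proved that non-zero ideals meet the centralizer of the neutral component, and they combined arguments on elements of minimal support with Ore localization to decide simplicity.

Here we use these methods in infinite rank, for a question which is not considered in \cite{HO}. By Hilbert's basis theorem, a finitely generated commutative algebra is Noetherian and finitely presented. A noncommutative one may have neither property, and it is an old question whether the first forces the second.

\begin{prob}\label{prob:fp}
Let $k$ be a field. Is every finitely generated Noetherian $k$-algebra finitely presented?
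\end{prob}

The answer is positive for connected graded algebras \cite{Lewin}. Resco and Small \cite{RS} gave a counterexample over certain fields of characteristic $\ell>0$. It is a ring of differential operators over the field $\mathbb{F}_\ell(s_1,s_2,\ldots)$, regarded as an algebra over $k=\mathbb{F}_\ell(s_1^\ell,s_2^\ell,\ldots)$, and it depends on $k$ having an infinite purely inseparable extension. To the best of our knowledge, Problem \ref{prob:fp} has remained open in characteristic zero, and also over finite and over algebraically closed fields. Our first main result settles it for all fields.

\begin{thmA}
Let $k$ be any field. There is a $k$-algebra $A$, generated by four elements, such that:
\begin{enumerate}[{\rm (i)}]
\item $A$ is a simple domain with center $k$;
\item $A\otimes_kC$ is left and right Noetherian for every commutative Noetherian $k$-algebra $C$;
\item $A$ is not finitely presented.
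\end{enumerate}
\end{thmA}

Assertion (ii) says that $A$ is \emph{strongly Noetherian} in the sense of \cite{ASZ}. One may still hope for some of the consequences that a positive answer to Problem \ref{prob:fp} would have had.

\begin{prob}
Does every finitely generated Noetherian algebra embed in a finitely presented one? Are there only countably many finitely generated Noetherian algebras over a countable field?
\end{prob}

Both answers are negative (see Section \ref{sec:presentations}).

\begin{thmB}
Let $k$ be any field. There are $2^{\aleph_0}$ algebras as in Theorem A, pairwise non-isomorphic as rings, none of which admits a ring homomorphism to a non-zero finitely presented algebra over a field.
\end{thmB}

The third problem concerns finitely generated rings, that is, algebras over $\Z$.

\begin{prob}
Which fields occur as centers of finitely generated simple Noetherian rings?
\end{prob}

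Such a field must be countable (a term which for us includes finite). Hall \cite{Hall} found two-generator soluble groups with large centers, and Irving \cite{Irving} constructed finitely generated simple Ore domains with large centers. We show that the Noetherian condition imposes no restriction.

\begin{thmC}
Every countable field is the center of a simple Noetherian domain of left and right Krull dimension one which is generated as a ring by four elements.
\end{thmC}

All three theorems come from one construction. We take a quantum torus with variables $y_i$, $i\in\Z$, over a rational function field $K$, and adjoin a unit $t$ which shifts the variables. Following Hall's idea, we store infinitely many independent parameters in the commutators of the conjugates of one generator. The decisive point is that $t$ also acts on $K$. This allows all the $q_{ij}$, $i<j$, to be multiplicatively independent, and then the torus is Noetherian in spite of its infinite rank (Theorem \ref{thm:torus_noetherian}). If $t$ acts trivially on the coefficients, the torus is never Noetherian (Example \ref{ex:constant}).

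Simplicity is proved in Section \ref{sec:simplicity} by the minimal support argument of \cite[Theorem A and Section 7.2]{HO}. The chain conditions are proved in Section \ref{sec:ore} by Ore localization. There we start from a lower bound for modules over generic tori of finite rank, due to McConnell and Pettit \cite{MP}, and turn it into a bound on lengths which does not depend on the rank. Section \ref{sec:examples} contains examples, and in Section \ref{sec:comparison} we compare our algebras with related graded rings.

\section{Preliminaries}

\subsection{Notation and definitions}\label{sec:notation}

All rings and homomorphisms are unital, and modules are right modules. \emph{Noetherian} means left and right Noetherian. We write $U(R)$ for the unit group of a ring $R$ and $Z(R)$ for its center. For Ore localization, skew Laurent rings and Krull dimension we refer to \cite{GW}. In particular, a skew Laurent ring $R[t^{\pm1};\si]$, in which $trt^{-1}=\si(r)$, is Noetherian if $R$ is, and is a domain if $R$ is.

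An Ore domain $R$ has a division ring of fractions $\Frac R$. The \emph{rank} of an $R$-module $M$ is the dimension of $M\otimes_R\Frac R$ over $\Frac R$, taken in $\Z_{\ge0}\cup\{\infty\}$. It is additive on short exact sequences, and the rank of an ascending union is the supremum of the ranks. The rank is zero exactly when $M$ is \emph{torsion}, that is, when every element has a non-zero annihilator.

A $k$-algebra is \emph{finitely presented} if it is the quotient of a free algebra of finite rank by a finitely generated two-sided ideal. In that case, every surjection onto it from a finitely generated $k$-algebra has a finitely generated kernel.

We shall use the following observation in the examples. Suppose that $R'$ is a free left module over a subring $R$, with a basis containing $1$. Then $IR'\cap R=I$ for every right ideal $I$ of $R$. Hence $R$ is right Noetherian if $R'$ is.

\subsection{Quantum tori of infinite rank}

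Let $T=T(C,\bq)$ be the quantum torus \eqref{eq:torus} with index set $\Z$. It is a free $C$-module on the ordered monomials $y^\alpha=\prod_iy_i^{\alpha_i}$, where $\alpha$ runs over the group $\Z^{(\Z)}$ of finitely supported integer sequences. The product $y^\alpha y^\beta$ equals $y^{\alpha+\beta}$ times a product of entries of $\bq$.

For $S\subseteq\Z$, let $T_S$ be the $C$-subalgebra generated by the $y_i^{\pm1}$ with $i\in S$. The monomials in the remaining variables form a basis of $T$ as a left and as a right $T_S$-module. If $S$ is finite, then $T_S$ is an iterated skew Laurent ring over $C$. If $C$ is a field, then each $T_S$ is therefore a directed union of Noetherian domains, and hence an Ore domain.

\begin{definition}
The matrix $\bq$ is \emph{generic} over $C$ if, for every prime ideal $\mathfrak{p}$ of $C$, the images in $\Frac(C/\mathfrak{p})$ of the elements $q_{ij}$, $i<j$, are multiplicatively independent.
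\end{definition}

\begin{remark}\label{rem:generic}
If $\bq$ is generic over a field $K$, then it is generic over every commutative $K$-algebra $C$, since $K$ embeds in each $\Frac(C/\mathfrak{p})$. Moreover $T^{\op}$ is the quantum torus with matrix $(q_{ij}^{-1})$, which is generic whenever $\bq$ is. It will therefore be enough to prove chain conditions on the right.
\end{remark}

\subsection{The algebra $A(F,\bp)$}\label{sec:construction}

Let $F$ be a countable field. Put
\[P=F[x^{\pm1},z^{\pm1}],\qquad K=F(x,z),\]
and let $\si$ be the $F$-automorphism of $P$ and of $K$ given by
\[\si(x)=z,\qquad \si(z)=xz.\]
It acts on exponent vectors by the matrix $E=\left[\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right]$, whose eigenvalues are $(1\pm\sqrt5)/2$. Thus no power $E^m$ with $m\ne0$ fixes a non-zero vector.

The ring $P$ is a unique factorization domain. Call two irreducible elements $p,p'\in P$ \emph{equivalent} if $p'$ is an associate of $\si^i(p)$ for some $i\in\Z$. Equivalent elements have the same number of terms.

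\begin{lemma}\label{lem:field}
The fixed field of $\si$ in $K$ is $F$. Furthermore, there is a countably infinite set $\Pi$ of irreducible elements of $P$ such that:
\begin{enumerate}[{\rm (i)}]
\item the elements $\si^i(p)$, for $(i,p)\in\Z\times\Pi$, are multiplicatively independent;
\item these elements and their inverses generate $K$ as a ring.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that an irreducible $p$ is an associate of $\si^m(p)$, where $m\ne0$. Then $E^m$ permutes the finite set of differences of exponent vectors of $p$. This set contains a non-zero vector, because $p$ is not a unit. Some positive power of $E^m$ fixes that vector, which is impossible. So $\si$ has no finite orbit on the classes of associated irreducible elements.

It follows that a non-zero $\si$-fixed element of $K$ has no irreducible factors in its reduced numerator or denominator. It is thus of the form $cx^az^b$ with $c\in F$, and $(a,b)=0$ since $E$ fixes $(a,b)$.

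List the elements of $U(F)\cup\{x,x^{-1}\}$ as an infinite sequence $a_1,a_2,\ldots$, with repetitions allowed. For $m\ge1$ put
\[g_m=z+x^2+x^3+\cdots+x^{2m},\qquad g_m'=g_m+a_m.\]
Each of these has the form $z+h$ with $0\ne h\in F[x^{\pm1}]$. It is irreducible, since $P/(z+h)\cong F[x^{\pm1},h^{-1}]$ is a domain. The elements $g_m$ and $g'_m$ have $2m$ and $2m+1$ terms respectively, so they are all pairwise inequivalent. Extend them to a set $\Pi$ of representatives of all equivalence classes. This set is countably infinite.

The elements $\si^i(p)$ are pairwise non-associated irreducible elements, which gives (i). The ring in (ii) is $\si$-stable and contains every $a_m=g'_m-g_m$, so it contains $P$. It also contains the inverse of an associate of each irreducible element of $P$. Hence it equals $K$.
\end{proof}

Fix such a set $\Pi$. An \emph{enumeration} is a sequence $\bp=(p_1,p_2,\ldots)$ in which each element of $\Pi$ occurs exactly once. There are $2^{\aleph_0}$ enumerations. Given one, define $\bq$ by
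\begin{equation}\label{eq:q}
q_{ij}=\si^i(p_{j-i}),\qquad i<j.
\end{equation}
By Lemma \ref{lem:field}(i), $\bq$ is generic over $K$. Since $\si(q_{ij})=q_{i+1,j+1}$, the map $\si$ extends to a ring automorphism of $T(K,\bq)$ with $\si(y_i)=y_{i+1}$.

\begin{definition}
We put $A(F,\bp)=T(K,\bq)[t^{\pm1};\si]$ and $y=y_0$.
\end{definition}

For every commutative $F$-algebra $C$ we have
\begin{equation}\label{eq:basechange}
A(F,\bp)\otimes_FC=T(K\otimes_FC,\bq)[t^{\pm1};\si],
\end{equation}
and $K\otimes_FC$ is a localization of the polynomial ring $C[x,z]$.

\begin{lemma}\label{lem:generators}
$A(F,\bp)$ is generated as a ring by $y,y^{-1},t,t^{-1}$.
\end{lemma}

\begin{proof}
The subring which these elements generate contains $y_i^{\pm1}=t^iy^{\pm1}t^{-i}$. Hence it contains the elements
\begin{equation}\label{eq:commutator}
y_iy_{i+n}y_i^{-1}y_{i+n}^{-1}=\si^i(p_n),\qquad i\in\Z,\ n\ge1,
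\end{equation}
and their inverses. By Lemma \ref{lem:field}(ii) it contains $K$.
\end{proof}

\section{Centralizers and simplicity of $A(F,\bp)$}\label{sec:simplicity}

In this section $A=A(F,\bp)$ and $T=T(K,\bq)$. The ring $A$ is graded by the wreath product $\Z\wr\Z=\Z^{(\Z)}\rtimes\Z$, with homogeneous components $Ky^\alpha t^m$. The neutral component is $K$, and every non-zero homogeneous element is a unit. For $a\in A$, let $\Supp(a)$ be the set of degrees in which $a$ has a non-zero component.

\begin{lemma}\label{lem:centralizers}
The centralizer of $K$ in $A$ is $T$. Moreover, $Z(T)=K$ and $Z(A)=F$.
\end{lemma}

\begin{proof}
Let $a=\sum_ma_mt^m$ with $a_m\in T$. Then
\[ax-xa=\sum_m(\si^m(x)-x)a_mt^m,\]
and $\si^m(x)\ne x$ for $m\ne0$. Since $K$ is central in $T$, the first assertion follows.

Let $a=\sum_\alpha c_\alpha y^\alpha\in Z(T)$, and choose $j$ larger than the index of every variable occurring in $a$. Then
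\[y_j^{-1}ay_j=\sum_\alpha c_\alpha\Big(\prod_{i<j}q_{ij}^{\alpha_i}\Big)y^\alpha.\]
Since $\bq$ is generic, $c_\alpha=0$ for $\alpha\ne0$. Thus $Z(T)=K$. It follows that $Z(A)$ consists of the elements of $K$ which commute with $t$, so $Z(A)=F$ by Lemma \ref{lem:field}.
\end{proof}

\begin{theorem}\label{thm:simple}
For every field extension $k$ of $F$, the algebra $A\otimes_Fk$ is a simple domain with center $k$.
\end{theorem}

\begin{proof}
Let $J$ be a non-zero ideal of $A$, and take $0\ne a\in J$ with $|\Supp(a)|$ minimal. After multiplication by a homogeneous unit, we may assume that the neutral component of $a$ is $1$.

For $u\in U(K)$, the element $uau^{-1}-a$ lies in $J$. Its support is contained in $\Supp(a)$ and omits the neutral element, so it is zero. Hence $a$ centralizes $K$, and $a\in T$ by Lemma \ref{lem:centralizers}. Conjugation by $y_i$ preserves each homogeneous component of $T$, so the same argument now applies with $u=y_i$. Therefore $a\in Z(T)=K$, which means that $a=1$. This shows that $A$ is simple.

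A simple algebra with center $F$ becomes a simple algebra with center $k$ when the scalars are extended to $k$. Finally, $K\otimes_Fk$ is a domain, so $A\otimes_Fk$ is a domain by \eqref{eq:basechange}.
\end{proof}

\section{Ore localizations and chain conditions}\label{sec:ore}

\subsection{Generic quantum tori over a field}

In this subsection $L$ is a field, $\bq$ is generic over $L$, and $T=T(L,\bq)$.

Let $B\subseteq S\subseteq\Z$ and $D=\Frac T_B$. Conjugation by each $y_i$ preserves $T_B$ and extends to $D$. Hence $T_B\setminus\{0\}$ is an Ore set in $T_S$, and the localization is $\bigoplus_\beta y^\beta D$, where $y^\beta$ runs over the monomials in the variables indexed by $S\setminus B$. The localization of a $T_S$-module $M$ is $M\otimes_{T_B}D$.

For $i\in S$, let $\rk_iM$ be the rank of $M$ as a module over $T_{S\setminus\{i\}}$. For $0\ne a\in T$, let $w_i(a)$ be the difference between the largest and the smallest exponent of $y_i$ in $a$, and put
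\[w(a)=\sum_{i\in\Z}w_i(a).\]
This sum is finite. When $B=S\setminus\{i\}$, the localization above is a skew Laurent ring in $y_i$ over $D$, and the division algorithm gives
\begin{equation}\label{eq:width}
\rk_i(T_S/aT_S)=w_i(a),\qquad 0\ne a\in T_S.
\end{equation}

The next lemma, and the use of determinants to prove it, go back to McConnell and Pettit \cite{MP}. We include a proof of the form that we need.

\begin{lemma}\label{lem:lowerbound}
Let $S$ be finite and non-empty, and let $M$ be a non-zero $T_S$-module. Then $\rk_iM\ge1$ for some $i\in S$.
\end{lemma}

\begin{proof}
We may assume that $M=mT_S$ is cyclic. Choose $B\subseteq S$ maximal such that $M$ is not torsion over $T_B$. This is possible since $T_\varnothing=L$. It suffices to show that $|S\setminus B|\le1$.

Put $D=\Frac T_B$ and $V=M\otimes_{T_B}D\ne0$. For $i\in S\setminus B$, let $D_i=\bigoplus_{n\in\Z}y_i^nD$. By maximality of $B$, each element of $V$ is annihilated by a non-zero element of $D_i$, so it generates a $D_i$-module of finite dimension over $D$. Thus $WD_i$ is finite-dimensional for every finite-dimensional $D$-subspace $W$ of $V$. If $S\setminus B=\{i_1,\ldots,i_r\}$, then $V=(m\otimes1)DD_{i_1}\cdots D_{i_r}$. Hence $d=\dim_DV$ is finite and positive.

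Let $H\subseteq U(L)$ be the subgroup generated by the $q_{bs}$ with $b\in B$ and $s\in S$. Order the monomials of $T_B$ lexicographically. The leading coefficient is multiplicative modulo $H$, so it extends to a group homomorphism
\[\lc:U(D)\to U(L)/H.\]
For $s\in S$, the automorphism $\tau_s(a)=y_s^{-1}ay_s$ multiplies each monomial of $T_B$ by an element of $H$. Therefore $\lc\circ\tau_s=\lc$.

The Dieudonn\'e determinant \cite{Dieudonne} is a homomorphism from $\GL_d(D)$ to the abelianization of $U(D)$. It is trivial on elementary matrices and sends a diagonal matrix to the class of the product of its diagonal entries. Composing it with $\lc$ we get a homomorphism
\[\delta:\GL_d(D)\to U(L)/H.\]
Elementary and diagonal matrices generate $\GL_d(D)$. Hence $\delta(\tau_s(Y))=\delta(Y)$ for all $Y\in\GL_d(D)$ and $s\in S$.

Suppose now that $i,j\in S\setminus B$ are distinct. Let $v=(v_1,\ldots,v_d)$ be a basis of $V$. Multiplication by $y_s$ is a $\tau_s$-semilinear bijection of $V$, so $vy_s=vY_s$ for some $Y_s\in\GL_d(D)$. The relation $y_iy_j=q_{ij}y_jy_i$ gives
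\[Y_j\,\tau_j(Y_i)=q_{ij}\,Y_i\,\tau_i(Y_j).\]
Applying $\delta$ we obtain $q_{ij}^d\in H$. Since neither $i$ nor $j$ lies in $B$, this contradicts the genericity of $\bq$.
\end{proof}

A variable which does not occur in $a$ contributes nothing in \eqref{eq:width}. This is what allows us to pass to infinite rank.

\begin{prop}\label{prop:length}
For $0\ne a\in T$, the module $T/aT$ has length at most $w(a)$. In particular, $T$ is Noetherian.
\end{prop}

\begin{proof}
Let $aT\subseteq I_0\subsetneq I_1\subsetneq\cdots\subsetneq I_r$ be right ideals, and pick $b_s\in I_s\setminus I_{s-1}$. Choose a finite non-empty set $S$ such that $T_S$ contains $a,b_1,\ldots,b_r$. The right ideals $I_s\cap T_S$ of $T_S$ form a strictly increasing chain above $aT_S$. By Lemma \ref{lem:lowerbound}, the additive function $\sum_{i\in S}\rk_i$ is at least $1$ on each of the $r$ factors. By \eqref{eq:width}, its value on $T_S/aT_S$ is $w(a)$. Hence $r\le w(a)$.

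Every non-zero right ideal $I$ contains some $a\ne0$, and $I/aT$ has finite length. So $I$ is finitely generated.
\end{proof}

\begin{corollary}\label{cor:ranks}
Let $M$ be a $T$-module.
\begin{enumerate}[{\rm (i)}]
\item If $M\ne0$, then $\rk_iM\ge1$ for some $i\in\Z$.
\item If $M$ is finitely generated and torsion, then $\rk_iM=0$ for all but finitely many $i$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) We may assume that $M=T/I$. By Proposition \ref{prop:length}, $I=JT$ for a proper right ideal $J$ of some $T_S$ with $S$ finite and non-empty. Then $M=\bigoplus_\beta(T_S/J)y^\beta$, where $y^\beta$ runs over the monomials in the variables outside $S$. Lemma \ref{lem:lowerbound} provides $i\in S$ and an element of $T_S/J$ with zero annihilator in $T_{S\setminus\{i\}}$. Its annihilator in $T_{\Z\setminus\{i\}}=\bigoplus_\beta T_{S\setminus\{i\}}y^\beta$ is then zero as well.

(ii) $M$ is a quotient of a finite direct sum of modules $T/aT$ with $a\ne0$. Now apply \eqref{eq:width}.
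\end{proof}

\subsection{Generic quantum tori over a Noetherian ring}

The coefficient ring in \eqref{eq:basechange} need not be a field, even when $C$ is one. We therefore need the following extension of Proposition \ref{prop:length}.

\begin{theorem}\label{thm:torus_noetherian}
If $C$ is a commutative Noetherian ring and $\bq$ is generic over $C$, then $T=T(C,\bq)$ is Noetherian.
\end{theorem}

\begin{proof}
Suppose that $T$ is not right Noetherian. Choose an ideal $\mathfrak{a}$ of $C$ which is maximal such that $T/\mathfrak{a}T=T(C/\mathfrak{a},\bq)$ is not right Noetherian. Genericity passes to $C/\mathfrak{a}$, so we may assume that $\mathfrak{a}=0$. Then $T/cT$ is right Noetherian for every non-zero $c\in C$.

If $bc=0$ for non-zero $b,c\in C$, then $bT$ is a cyclic module over $T/cT$. Both $bT$ and $T/bT$ are then Noetherian modules, contrary to our assumption. Hence $C$ is a domain. Let $L=\Frac C$.

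Let $I$ be a right ideal of $T$. By Proposition \ref{prop:length}, the right ideal $IL$ of $T(L,\bq)$ is generated by finitely many elements $a_1,\ldots,a_n\in I$. Put $I_0=\sum_ja_jT$. Then $I/I_0$ is contained in the $C$-torsion submodule $N$ of $T/I_0$.

Choose a finite set $S$ with $a_1,\ldots,a_n\in T_S$, and let $M=T_S/\sum_ja_jT_S$. The $C$-torsion submodule $M'$ of $M$ is finitely generated over the Noetherian ring $T_S$. As $C$ is central, $M'c=0$ for some non-zero $c\in C$. Since $T$ is free over $T_S$, the module $T/I_0=M\otimes_{T_S}T$ is, as a $C$-module, a direct sum of copies of $M$, and $N=M'\otimes_{T_S}T$. Thus $N$ is a finitely generated module over the right Noetherian ring $T/cT$. It follows that $I/I_0$ is finitely generated, and hence so is $I$. This is a contradiction.
\end{proof}

\subsection{Chain conditions in $A(F,\bp)$}

\begin{corollary}\label{cor:strongly}
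$A(F,\bp)\otimes_FC$ is Noetherian for every commutative Noetherian $F$-algebra $C$.
\end{corollary}

\begin{proof}
The ring $K\otimes_FC$ is Noetherian, being a localization of $C[x,z]$, and $\bq$ is generic over it by Remark \ref{rem:generic}. Apply Theorem \ref{thm:torus_noetherian} and \eqref{eq:basechange}.
\end{proof}

Over $F$ itself we can say more. The following result is needed only for Theorem C.

\begin{theorem}\label{thm:krull}
$A(F,\bp)$ has left and right Krull dimension one.
\end{theorem}

\begin{proof}
Write $A=A(F,\bp)$ and $T=T(K,\bq)$. The domain $A$ is not Artinian, since $1+t$ is not a unit. It is enough to show that $N=A/aA$ has finite length for every $a\ne0$. The same proof applies to $A^{\op}$, which is again a skew Laurent ring for the shift of a generic torus over $K$.

On any $A$-module, multiplication by $t$ is a bijection which is semilinear with respect to the isomorphism $\si^{-1}:T_{\Z\setminus\{i\}}\to T_{\Z\setminus\{i-1\}}$. So the ranks $\rk_i$ of an $A$-module do not depend on $i$. By Corollary \ref{cor:ranks}(i),
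\begin{equation}\label{eq:allranks}
\rk_iM\ge1\quad\text{for every non-zero $A$-module $M$ and every $i\in\Z$.}
\end{equation}

We may assume that $a=\sum_{j=0}^dt^ja_j$, where $a_j\in T$ and $a_0,a_d\ne0$. Let $N'$ be the image of $\bigoplus_{0\le j<d}t^jT$ in $N$. It is a finitely generated $T$-submodule. We have
\[at^m=\sum_{j=0}^dt^{j+m}\si^{-m}(a_j).\]
Add to $N'$ successively the images of $t^{d+m}T$ for $m=0,1,2,\ldots$, and then those of $t^mT$ for $m=-1,-2,\ldots$. This exhausts $N$. The factors are quotients of $T/\si^{-m}(a_d)T$ for $m\ge0$, and of $T/\si^{-m}(a_0)T$ for $m<0$. So $N/N'$ is torsion over $T$, and $N$ has rank at most $d$ over $T$. Since $w_i(\si^{-m}(b))=w_{i+m}(b)$, equation \eqref{eq:width} also gives
\begin{equation}\label{eq:tailbound}
\rk_i(N/N')\le w(a_0)+w(a_d)\qquad\text{for all $i\in\Z$.}
\end{equation}

Let $N_0\subsetneq\cdots\subsetneq N_r$ be $A$-submodules of $N$, and consider the exact sequences of $T$-modules
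\[0\to\frac{N_s\cap N'}{N_{s-1}\cap N'}\to\frac{N_s}{N_{s-1}}\to\frac{N_s+N'}{N_{s-1}+N'}\to0.\]
For at least $r-d$ values of $s$, the middle term is torsion over $T$. For these $s$ the left term is finitely generated and torsion. By Corollary \ref{cor:ranks}(ii) there is an $i$ such that $\rk_i$ vanishes on all these left terms. By \eqref{eq:allranks}, $\rk_i$ is at least $1$ on the corresponding right terms. Now \eqref{eq:tailbound} yields $r\le d+w(a_0)+w(a_d)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Given a countable field $F$, take $A(F,\bp)$ for any enumeration $\bp$. Combine Lemma \ref{lem:generators}, Theorem \ref{thm:simple}, Corollary \ref{cor:strongly} and Theorem \ref{thm:krull}.
\end{proof}

\section{Presentations of $A(F,\bp)$}\label{sec:presentations}

For a field extension $k$ of $F$, write $A_k(\bp)=A(F,\bp)\otimes_Fk$.

\subsection{Failure of finite presentability}

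Let $\Phi$ be the group algebra over $k$ of the free group on three letters $\xi,\eta,\theta$. Let
\[\pi_{\bp}:\Phi\to A_k(\bp),\qquad \xi\mapsto x,\quad\eta\mapsto y,\quad\theta\mapsto t.\]
This $k$-algebra homomorphism is surjective by Lemma \ref{lem:generators}. The next two lemmas show that the relations among $x,y,t$ determine $\bp$, although each single relation sees only finitely many of its terms.

\begin{lemma}\label{lem:determines}
Let $R$ be a non-zero ring. If two ring homomorphisms $\varphi:A(F,\bp)\to R$ and $\varphi':A(F,\bp')\to R$ agree on $F$ and on $x,y,t$, then $\bp=\bp'$.
\end{lemma}

\begin{proof}
The maps agree on $z=txt^{-1}$, and hence on $P$. They also agree on every $y_i$. By \eqref{eq:commutator} we get $\varphi(p_n)=\varphi'(p_n')=\varphi(p_n')$ for all $n$. Since $A(F,\bp)$ is simple, $\varphi$ is injective, and so $p_n=p'_n$.
\end{proof}

\begin{lemma}\label{lem:local}
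For each $f\in\Phi$ there is an integer $n$ with the following property. If $\bp$ and $\bp'$ have the same first $n$ terms, then $\pi_{\bp}(f)=0$ if and only if $\pi_{\bp'}(f)=0$.
\end{lemma}

\begin{proof}
Put $\xi_i=\theta^i\xi\theta^{-i}$ and $\eta_i=\theta^i\eta\theta^{-i}$. There is an $r\ge0$ such that $f=\sum_mf_m\theta^m$, where each $f_m$ is a $k$-linear combination of words in the $\xi_i^{\pm1}$ and $\eta_i^{\pm1}$ with $i\in S=\{-r,\ldots,r\}$. By \eqref{eq:basechange}, $\pi_{\bp}(f)=0$ if and only if each $f_m$ vanishes under the substitution $\xi_i\mapsto\si^i(x)$, $\eta_i\mapsto y_i$. This substitution takes values in the quantum torus over $K\otimes_Fk$ with matrix $(q_{ij})_{i,j\in S}$. By \eqref{eq:q}, that matrix depends only on $p_1,\ldots,p_{2r}$. We may therefore take $n=2r$.
\end{proof}

\begin{theorem}\label{thm:notfp}
For every enumeration $\bp$ and every field extension $k$ of $F$, the $k$-algebra $A_k(\bp)$ is not finitely presented.
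\end{theorem}

\begin{proof}
Suppose that it is. Then the ideal $\ker\pi_{\bp}$ has a finite generating set. Choose $n$ as in Lemma \ref{lem:local}, valid for all of these generators, and let $\bp'$ be obtained from $\bp$ by interchanging $p_{n+1}$ and $p_{n+2}$. Then $\ker\pi_{\bp}\subseteq\ker\pi_{\bp'}$, so there is a $k$-algebra homomorphism $A_k(\bp)\to A_k(\bp')$ which sends $x,y,t$ to $x,y,t$. Apply Lemma \ref{lem:determines} to its restriction to $A(F,\bp)$ and to the inclusion of $A(F,\bp')$ in $A_k(\bp')$. We get $\bp=\bp'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $F$ be any countable subfield of $k$, for instance the prime field, and take $A=A_k(\bp)$. It is generated by four elements by Lemma \ref{lem:generators}. Assertion (i) is Theorem \ref{thm:simple} and assertion (iii) is Theorem \ref{thm:notfp}. Since $A\otimes_kC=A(F,\bp)\otimes_FC$, assertion (ii) follows from Corollary \ref{cor:strongly}.
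\end{proof}

\subsection{Embeddings and isomorphism classes}

\begin{proof}[Proof of Theorem B]
Let $F$ be the prime field of $k$. Say that a non-zero ring $R$ \emph{realizes} $\bp$ if there is a ring homomorphism $A(F,\bp)\to R$. There is at most one ring homomorphism $F\to R$. By Lemma \ref{lem:determines}, a countable ring therefore realizes only countably many enumerations. By Lemma \ref{lem:generators}, if a directed union of subrings realizes $\bp$, then so does one of these subrings.

Let $R$ be a non-zero finitely presented algebra over a field $L$. The coefficients of a finite presentation lie in a finitely generated subfield $L_0$, so $R=R_0\otimes_{L_0}L$ with $R_0$ finitely presented over $L_0$. Thus $R$ is the directed union of the rings $R_0\otimes_{L_0}L_1$, where $L_1$ runs over the finitely generated subfields of $L$ containing $L_0$. Up to isomorphism there are only countably many finitely presented algebras over finitely generated fields, and each of them is countable. Hence the set $\mathcal{E}$ of enumerations which are realized by some finitely presented algebra over some field is countable. If $\bp\notin\mathcal{E}$, then $A_k(\bp)$ has no ring homomorphism to a non-zero algebra of this kind, because its subring $A(F,\bp)$ has none.

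Similarly, $A_k(\bp)$ is the directed union of the rings $A_{k_1}(\bp)$, where $k_1$ runs over the finitely generated subfields of $k$. These rings are countable and fall into countably many isomorphism classes. So $A_k(\bp)$ realizes only countably many enumerations. In particular, it is isomorphic as a ring to $A_k(\bp')$ for only countably many $\bp'$. The $2^{\aleph_0}$ enumerations outside $\mathcal{E}$ therefore give $2^{\aleph_0}$ isomorphism classes.
\end{proof}

\begin{corollary}
Over $\Q$, and over each finite prime field, there is a finitely generated simple Noetherian domain with unsolvable word problem.
\end{corollary}

\begin{proof}
Take $k=F$ to be the given field. The ideals $\ker\pi_{\bp}$ are pairwise distinct by Lemma \ref{lem:determines}, and only countably many subsets of $\Phi$ are recursive.
\end{proof}

\section{Examples}\label{sec:examples}

We first explain why $\si$ has to move the coefficients.

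\begin{exmp}\label{ex:constant}
Let $L$ be a field, and suppose that $q_{ij}=c_{j-i}\in U(L)$ depends only on $j-i$. Then $c_{-n}=c_n^{-1}$. For $n\ge1$ put $u_n=y_ny_{-n}$. We have
\[u_nu_m=c_{m-n}\,c_{-m-n}\,c_{m+n}\,c_{n-m}\,u_mu_n=u_mu_n.\]
So the $u_n^{\pm1}$ generate a commutative Laurent polynomial ring in infinitely many variables, over which $T(L,\bq)$ has a basis of monomials. By Section \ref{sec:notation}, neither $T(L,\bq)$ nor any skew Laurent extension of it is Noetherian, however the $c_n$ are chosen.
\end{exmp}

In Theorem \ref{thm:torus_noetherian} it is not enough to assume independence over the field of fractions.

\begin{exmp}
Let $C$ be the localization of $\Q[s]$ at the ideal $(s)$. For $i<j$ let $q_{ij}=1+n_{ij}s$, where the $n_{ij}$ are distinct positive integers. These elements are multiplicatively independent in $\Q(s)$. However, modulo $s$ the torus $T(C,\bq)$ becomes a commutative Laurent polynomial ring in infinitely many variables, so it is not Noetherian.
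\end{exmp}

A finitely presented algebra is defined over a finitely generated subfield, which is the starting point of reduction modulo primes. Noetherian algebras need not have this property.

\begin{exmp}
Take $F=\overline{\Q}$ and $A=A_{\C}(\bp)$. Suppose that $A\cong R\otimes_{k_0}\C$ as $\C$-algebras, where $R$ is an algebra over a finitely generated subfield $k_0$ of $\C$. Then $y^{\pm1},t^{\pm1}$ lie in $R\otimes_{k_0}k_1$ for some finitely generated field $k_1$ with $k_0\subseteq k_1\subseteq\C$. By Lemma \ref{lem:generators},
\[\overline{\Q}\subseteq(R\otimes_{k_0}k_1)\cap\C=k_1.\]
This is impossible, since subfields of finitely generated fields are finitely generated.
\end{exmp}

Finally, $C$ has to be commutative in Theorem A(ii). Finitely generated Noetherian algebras with a non-Noetherian tensor product were known before, see \cite{RS,Rogalski}. In the following example both factors are strongly Noetherian.

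\begin{exmp}
Let $A=A_k(\bp)$, $C=K\otimes_Fk$ and $T=T(C,\bq)$. In $T\otimes_CT^{\op}$ the elements $y_i\otimes y_i$ commute, because $q_{ij}q_{ji}=1$. Together with their inverses they generate a Laurent polynomial ring over $C$ in infinitely many variables, over which $T\otimes_CT^{\op}$ is free with basis $\{y^\alpha\otimes1\}$. So $T\otimes_CT^{\op}$ is not Noetherian, and neither is $T\otimes_kT^{\op}$, which maps onto it. The ring $A\otimes_kA^{\op}$ is free over $T\otimes_kT^{\op}$ with basis $\{t^m\otimes t^n\}$. Hence $A\otimes_kA^{\op}$ is not Noetherian.
\end{exmp}

\section{Comparison with other graded rings}\label{sec:comparison}

The ring $A(F,\bp)$ is simple although its neutral component is not maximal commutative. The same happens for the quantum torus of rank two in \cite[Example 8.1]{HO}. The grading groups in \cite{HO} are abelian, so that conjugation by homogeneous units preserves supports. For $\Z\wr\Z$ this fails, which is why the proof of Theorem \ref{thm:simple} has two stages.

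The units $y$ and $t$ generate a soluble group of derived length at most three, and $A(F,\bp)$ is a quotient of its integral group ring. In Hall's groups \cite{Hall} the commutators of the conjugates of $y$ are central, which is the situation of Example \ref{ex:constant}. In our group, conjugation by $t$ permutes them freely. As a result $A(F,\bp)$ is a Noetherian crossed product of a field by $\Z\wr\Z$, although no group algebra of $\Z\wr\Z$ is Noetherian.

The example of Resco and Small \cite{RS} is Noetherian because it is an Ore extension of a large extension field of $k$. That mechanism is not available over $\C$, since every proper extension field of $\C$ has uncountable dimension. In our construction the role of the large field is played by a generic quantum torus, which remains Noetherian under extension of scalars.

All the algebras $A_k(\bp)$ have exponential growth, since distinct words in $t$ and $yt$ have distinct degrees. Our method therefore does not decide Problem \ref{prob:fp} for algebras of finite Gelfand--Kirillov dimension.

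\begin{thebibliography}{ASZ99}

\bibitem[ASZ99]{ASZ}
M. Artin, L. W. Small and J. J. Zhang, \emph{Generic flatness for strongly Noetherian algebras}, J. Algebra \textbf{221} (1999), 579--610.

\bibitem[Die43]{Dieudonne}
J. Dieudonn\'e, \emph{Les d\'eterminants sur un corps non commutatif}, Bull. Soc. Math. France \textbf{71} (1943), 27--45.

\bibitem[GW04]{GW}
K. R. Goodearl and R. B. Warfield, Jr., \emph{An introduction to noncommutative Noetherian rings}, 2nd ed., Cambridge University Press, 2004.

\bibitem[Hal54]{Hall}
P. Hall, \emph{Finiteness conditions for soluble groups}, Proc. London Math. Soc. (3) \textbf{4} (1954), 419--436.

\bibitem[H\"O13]{HO}
J. T. Hartwig and J. \"Oinert, \emph{Simplicity and maximal commutative subalgebras of twisted generalized Weyl algebras}, J. Algebra \textbf{373} (2013), 312--339.

\bibitem[Irv80]{Irving}
R. S. Irving, \emph{Finitely generated simple Ore domains with big centres}, Bull. London Math. Soc. \textbf{12} (1980), 197--201.

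\bibitem[Lew74]{Lewin}
J. Lewin, \emph{A matrix representation for associative algebras. I}, Trans. Amer. Math. Soc. \textbf{188} (1974), 293--308.

\bibitem[MP88]{MP}
J. C. McConnell and J. J. Pettit, \emph{Crossed products and multiplicative analogues of Weyl algebras}, J. London Math. Soc. (2) \textbf{38} (1988), 47--55.

\bibitem[RS93]{RS}
R. Resco and L. W. Small, \emph{Affine Noetherian algebras and extensions of the base field}, Bull. London Math. Soc. \textbf{25} (1993), 549--552.

\bibitem[Rog04]{Rogalski}
D. Rogalski, \emph{Idealizer rings and noncommutative projective geometry}, J. Algebra \textbf{279} (2004), 791--809.

\end{thebibliography}

\end{document}
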